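\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[BO soliton resolution in a potential]{Soliton resolution for the Benjamin-Ono equation in an external potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the behavior as $t\to+\infty$ of solutions to
$$\text{(pBO)}\qquad u_t+(Hu_x-Vu+\tfrac12u^2)_x=0 .$$
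The potential $V$ need not be small or slowly varying, and the data are arbitrary in $H^1(\R)$. If $V$ is a smooth decreasing step, we prove that \emph{every} solution resolves into separating solitons and a remainder that tends to zero in $L^q$, $2<q<\infty$. If $V$ is a Schwartz function, we prove the same for every solution that is bounded in $L^2$, up to one additional term, which lies in a compact invariant set localized at the potential. This case includes the potentials for which Holmer \& Zhang \cite{HZ} followed a single soliton over a finite time. The proof combines a nonlinear \emph{local virial} inequality, whose main term is an exact square, with a Liouville theorem for large solutions of the Benjamin-Ono equation.
\end{abstract}

\maketitle

\section{Introduction}

Denote by $H$ the Hilbert transform, with symbol $i\sgn\xi$, and by $D=-H\partial_x$ the multiplier $|\xi|$. Benjamin \cite{Ben} and Ono \cite{Ono} derived the equation
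$$\text{(BO)}\qquad \partial_tu=\partial_x(Du-\tfrac12u^2)$$
for long internal waves. Its solitons are the functions $Q_{ct,c}$, where
$$Q_{a,c}(x)=cQ(c(x-a)),\qquad Q(x)=\frac4{1+x^2},\qquad c>0 .$$
Kenig \& Martel \cite{KM} proved that they are asymptotically stable. The equation is completely integrable \cite{BK,Nak}, and Gassot, G\'erard \& Miller \cite{GGM} recently used an explicit solution formula to prove the soliton resolution conjecture for sufficiently decaying data. For slower decay see Gassot \& G\'erard \cite{GG} and the preprint of Pan \& Tian \cite{PT}. Badreddine, Killip \& Vi\c san \cite{BKV} proved asymptotic stability of multisolitons in $L^2$.

We are concerned with the Hamiltonian perturbation
$$\text{(pBO)}\qquad \partial_tu=\partial_x(Du+Vu-\tfrac12u^2),$$
where $V$ is real and $V'$ is a Schwartz function. We write $V_\pm=V(\pm\infty)$. The energy
$$E(u)=E_0(u)+\tfrac12\int Vu^2,\qquad E_0(u)=\tfrac12\int uDu-\tfrac16\int u^3,$$
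is conserved, but the mass is not:
\begin{equation}\label{E:mass}
\frac{d}{dt}\int u^2=\int V'u^2 .
\end{equation}
The Lax spectrum is not conserved either, and no explicit formula is known.

By a \emph{solution} we mean a real distributional solution in $L^\infty_{\rm loc}([0,\infty);H^1)$. One exists for each datum in $H^1$. See \cite[\S1]{HZ}, or use the compactness method of \cite{ABFS}, in which the extra term is controlled by Gronwall's inequality. Our results apply to any such solution; uniqueness for (pBO) is never used.

Zhang \cite{Z} and Holmer \& Zhang \cite{HZ} considered $V(x)=W(hx)$, with $W\in C_c^\infty$ and $h\ll1$, and data within $h^{3/2}$ of one soliton. They found the motion of that soliton up to times of order $h^{-1}\ln h^{-1}$. This leaves open what happens later, and what happens to data that are far from a soliton. We address both questions without a small parameter.

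To measure convergence in $H^{1/2}$ on part of the line, we use the density
$$e[f](x)=\frac1{2\pi}\int\frac{(f(x)-f(y))^2}{(x-y)^2}\,dy,\qquad \int e[f]=\|D^{1/2}f\|_{L^2}^2 .$$
Where $V\approx V_\pm$, linear waves have group velocity at most $-V_\pm$. So for $\eta>0$ the set
$$\Omega_\eta(t)=\{x:\ |x|\ge\eta t,\ \ x/t+V_{\sgn x}\ge\eta\}$$
lies ahead of the radiation and away from the potential.

\begin{theorem}[soliton resolution for a step]\label{T:step}
Suppose that $V$ is nonincreasing and not constant, and let $u$ be any solution of (pBO). There exist a finite (possibly empty) or infinite sequence $c_1\ge c_2\ge\dots>0$ with $\sum c_j<\infty$, signs $\sigma_j$, $C^1$ paths $a_j(t)$, and a positive function $\delta(t)\to0$ such that
$$S(t)=\sum_{c_j>\delta(t)}Q_{a_j(t),c_j}$$
satisfies
\begin{equation}\label{E:res}
\lim_{t\to+\infty}\|u(t)-S(t)\|_{L^q(\R)}=0,\qquad 2<q<\infty .
\end{equation}
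Moreover, as $t\to+\infty$:
\begin{enumerate}
\item $\sigma_ja_j\to+\infty$, $\dot a_j\to c_j-V_{\sigma_j}$, and $|a_j-a_k|\to\infty$ for $j\ne k$;
\item $\int_{\Omega_\eta(t)}\big((u-S)^2+e[u-S]\big)\,dx\to0$ for every $\eta>0$.
\end{enumerate}
If $V$ is nondecreasing and not constant, then either $\|u(t)\|_{L^2}\to\infty$ or the same conclusions hold.
\end{theorem}

A localized potential can trap part of the solution. Apart from this, the conclusion is the same.

\begin{theorem}[soliton resolution for a localized potential]\label{T:loc}
Suppose that $V$ is a Schwartz function, for instance $V(x)=W(hx)$ with $W\in C_c^\infty$ and any $h>0$. Let $u$ be a solution of (pBO) with $\sup_{t\ge0}\|u(t)\|_{L^2}<\infty$. There exist $S(t)$ as above, satisfying (1) and (2) with all $\sigma_j=+$, a bounded set $\cK\subset H^{1/2}$, and functions $u_{\rm core}(t)\in\cK$ such that
$$\lim_{t\to+\infty}\|u(t)-S(t)-u_{\rm core}(t)\|_{L^q(\R)}=0,\qquad 2<q<\infty .$$
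The set $\cK$ is compact in each of these spaces $L^q$. It is a union of orbits of weak solutions of (pBO) defined for all $t\in\R$, and these solutions do not radiate, in the sense that
\begin{equation}\label{E:nonrad}
\lim_{R\to\infty}\ \sup_{\varphi\in\cK}\int_{|x|\ge R}e[\varphi]\,dx=0 .
\end{equation}
\end{theorem}

The term $u_{\rm core}$ cannot be omitted, even for slowly varying potentials (Remark \ref{R:core}). The $L^2$ bound in Theorem \ref{T:loc} is a hypothesis, and we do not know whether it can fail. We do not show that $\cK$ consists of stationary solutions, that the remainder scatters, or that the $c_j$ are distinct or finite in number.

We know of no earlier description of large solutions of (pBO) as $t\to\infty$ for nonconstant $V$. For generalized KdV equations, Mu\~noz \cite{Mun} followed a single soliton through a slowly varying monotone medium for all time. The best known large data resolution theorems without integrability concern energy-critical wave equations under symmetry; see \cite{DKM,JL}, and \cite{JLX} for a potential. Theorem \ref{T:loc} has the form of Tao's compact attractor theorem for NLS in high dimensions \cite{Tao1}. Here the dimension is one, and the parts that leave the origin are identified as exact solitons with limiting speeds.

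The proofs rest on two further theorems. Let $\Pi$ be the projection onto positive frequencies, and set
\begin{gather*}
P=Du-\tfrac12u^2,\qquad m=\tfrac12u^2,\qquad p=\tfrac13u^3-uDu,\qquad s=P(P+Du),\\
p_\pm=p-V_\pm m,\qquad \cA[u]=u^2-|\Pi u|^2-2Du .
\end{gather*}
Let $\cG$ be the class of smooth real functions $\Gamma$ that vanish on $(-\infty,z_0]$ for some $z_0>0$ and have $\Gamma''\in C_c^\infty$.

\begin{theorem}[nonlinear local virial estimate]\label{T:virial}
Let $u$ be a solution of (pBO) that is bounded in $H^{1/2}$, let $\Gamma\in\cG$, and let $\sigma=\pm$. On some time interval, let $a(t)\ge0$ be affine and let $R(t)\ge1$ be smooth, with $|\dot a|+|\dot R|\le B$. Put
$$z=\frac{\sigma x-a(t)}{R(t)},\qquad G=R\,\Gamma(z),\qquad F(t)=\int(G_t\,m+G_x\,p_\sigma)\,dx .$$
Then $F$ is locally absolutely continuous and, with $b=V_\sigma+\sigma(\dot a+z\dot R)$,
\begin{equation}\label{E:virial}
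\frac{dF}{dt}=\frac1{2R}\int\Gamma''(z)\big(\cA[u]-bu\big)^2dx+O\big(R^{-3/2}+|\ddot R|\big).
\end{equation}
The constant depends only on $V$, $\Gamma$, $B$ and $\sup_t\|u(t)\|_{H^{1/2}}$.
\end{theorem}

\begin{theorem}[nonlinear Liouville property]\label{T:Liouville}
Let $c\in\R$, and let $\varphi\in L^\infty(\R;H^{1/2})$ be a real distributional solution of
\begin{equation}\label{E:BOc}
\partial_\tau\varphi=\partial_y(D\varphi+c\varphi-\tfrac12\varphi^2).
\end{equation}
Suppose that
\begin{equation}\label{E:hyp}
\lim_{R\to\infty}\frac1R\int_0^R\int_{|y|\le R/4}\big(\cA[\varphi]-c\varphi\big)^2dy\,d\tau=0 .
\end{equation}
Then either $\varphi\equiv0$, or $c>0$ and $\varphi\equiv Q_{y_0,c}$ for some $y_0$.
\end{theorem}

The argument runs as follows. For (BO), $p$ is the flux of $m$ and $s$ is the flux of $p$. These three densities behave like the first three moments of a distribution of velocities, and the corresponding variance is a square (Lemma \ref{L:square}). Only local conservation laws are involved, so it is enough to use weights that vanish near the potential.

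We first apply Theorem \ref{T:virial} with $R=t$, to show that the distribution of mass among the velocities $x/t\neq0$ converges. We then take any sequence $(t_n,x_n)$ with $t_n,|x_n|\to\infty$, and a weight that has a fixed width at $(t_n,x_n)$ and widens slowly in both time directions. By the first step, $F$ has nearly the same value at times $\frac23t_n$ and $2t_n$. The square in \eqref{E:virial} is therefore small in between. By Theorem \ref{T:Liouville}, the weak limit of $u(t_n,x_n+\cdot)$ is zero or a soliton. Since $t_n$ is arbitrary, we obtain resolution for all large times, and not only along a sequence.

Several ideas are borrowed. Convex weights of the form $t\Gamma(x/t)$ come from the work of Graf \cite{Graf} and Derezi\'nski \cite{Der} on many-body scattering. The flux relations for (BO) are classical, and underlie the nonlinear vector field of Ifrim \& Tataru \cite{IT}. Tao \cite{Tao2} compared mass and energy fluxes for defocusing gKdV. The reduction to a Liouville theorem is the strategy of Martel \& Merle \cite{MM}, used near one soliton in \cite{KM,HZ}. The square is suggested by the description of the conserved quantities through the Lax operator in \cite{KLV}.

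Sections \ref{S:notation}--\ref{S:comm} contain the algebraic, spectral and commutator lemmas. Theorem \ref{T:virial} is proved in \S\ref{S:virial} and applied in \S\ref{S:appl}. Theorem \ref{T:Liouville} is proved in \S\ref{S:Liouville}, and Theorems \ref{T:step} and \ref{T:loc} in \S\ref{S:res}.

\section{Notation and basic computations}\label{S:notation}

We take $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, and write $H^\alpha_+=\Pi H^\alpha$, $L^2_+=H^0_+$. If $u$ is real and $\psi=\Pi u$, then $u=2\Re\psi$ and $Du=2\partial_x\Im\psi$. The symbol $\wk$ denotes weak convergence in $H^{1/2}$, which implies strong convergence in $L^q_{\rm loc}$ for $q<\infty$.

The pointwise identity $fDf=e[f]+\frac12D(f^2)$ gives
\begin{equation}\label{E:kin}
\int g\,fDf=\int g\,e[f]+\tfrac12\int(Dg)f^2 .
\end{equation}
On a unit interval $I$ we have $\|f\|_{L^3(I)}^3\lesssim\|f\|_{L^2(I)}\|f\|^2_{H^{1/2}(I)}$. Summing over the intervals $(k,k+1)$ that meet a set $\Omega$, we get
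\begin{equation}\label{E:L3}
\|f\|_{L^3(\Omega)}^3\lesssim\|f\|_{H^{1/2}}^2\,\sup_{x\in\Omega}\|f\|_{L^2(x-1,x+1)} .
\end{equation}

The soliton satisfies $DQ_{a,c}+cQ_{a,c}-\frac12Q_{a,c}^2=0$, and
\begin{equation}\label{E:Qint}
\int m[Q_{a,c}]=4\pi c,\qquad\int p[Q_{a,c}]=4\pi c^2 .
\end{equation}
We use the sharp Gagliardo-Nirenberg inequality
\begin{equation}\label{E:GN}
\int|f|^3\le\frac3{2\sqrt\pi}\|D^{1/2}f\|_{L^2}\|f\|_{L^2}^2 .
\end{equation}
Its optimizers are exactly the multiples of the $Q_{a,c}$; see Amick \& Toland \cite{AT} and Frank \& Lenzmann \cite{FL}. By \eqref{E:GN} and conservation of $E$, a solution that is bounded in $L^2$ is bounded in $H^{1/2}$.

\begin{lemma}[the variance is a square]\label{L:square}
Let $u\in H^1$ be real, let $\psi=\Pi u$, and let $b$ be a real function. Then, pointwise,
$$\tfrac12(\cA[u]-bu)^2=s-2bp+b^2m+\tfrac43\partial_x(\Im\psi)^3+\tfrac12\Re\psi^4-\tfrac23b\Re\psi^3 .$$
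\end{lemma}

\begin{proof}
Put $n=|\psi|^2$. Then $\cA=-2P-n$, $s=2P^2+\frac12Pu^2$ and $\frac12u^2=n+\Re\psi^2$. Hence
\begin{align*}
\tfrac12\cA^2-s&=P(n-\Re\psi^2)+\tfrac12n^2\\
&=(Du)(n-\Re\psi^2)+(\Re\psi^2)^2-\tfrac12n^2 .
\end{align*}
Since $n-\Re\psi^2=2(\Im\psi)^2$, the first term is $\frac43\partial_x(\Im\psi)^3$. The other two add up to $\frac12\Re\psi^4$. Finally, $u^3=3un+2\Re\psi^3$ gives $u\cA=2p+\frac23\Re\psi^3$.
\end{proof}

\begin{lemma}[weak limits]\label{L:limit}
Let $u$ be a solution bounded in $H^{1/2}$. Let $t_n\to\infty$, $x_n\in\R$, and let $w_n$ be a bounded real sequence. Put $\varphi_n(\tau,y)=u(t_n+\tau,x_n+w_n\tau+y)$. Along a subsequence, $\varphi_n(\tau)\wk\varphi(\tau)$ for all $\tau\in\R$, with $\varphi$ weakly continuous. For each $\tau$, $\varphi_n^2\to\varphi^2$ and $\cA[\varphi_n]\to\cA[\varphi]$ as distributions.
\end{lemma}

\begin{proof}
The derivatives $\partial_\tau\varphi_n$ are bounded in $H^{-3/2}$, so the Arzel\`a-Ascoli theorem applies. Both $\varphi_n(\tau)$ and $\Pi\varphi_n(\tau)$ converge weakly in $H^{1/2}$, hence strongly in $L^2_{\rm loc}$.
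\end{proof}

\section{Spectral properties of the Lax operator}\label{S:spectral}

For real $\varphi\in L^2$, define an operator on $L^2_+$ by
$$Lf=\Pi(\varphi f)-2Df .$$
This is $-2$ times the usual Lax operator of (BO). We have $\|\varphi(\kappa+2D)^{-1}\|_{L^2\to L^2}\lesssim\kappa^{-1/2}\|\varphi\|_{L^2}$. Thus $L$ is self-adjoint with domain $H^1_+$. For $\kappa\ge\kappa_0(\|\varphi\|_{L^2})$, the operator $(\kappa-L)^{-1}$ maps $L^2_+\to H^1_+$, and by duality $H^{-1}_+\to L^2_+$, with norm controlled by $\kappa$ and $\|\varphi\|_{L^2}$.

Let $\varphi\in H^{1/2}$ and $\psi=\Pi\varphi$. Since $\Pi(\varphi\psi)=\psi^2+\Pi|\psi|^2$, we have $2\Re L\psi=\cA[\varphi]$. Therefore
\begin{equation}\label{E:LA}
(L-c)\psi=\Pi\big(\cA[\varphi]-c\varphi\big).
\end{equation}

We quote two facts about the unperturbed equation.

\begin{proposition}[from \cite{MP} and \cite{KLV}]\label{P:BO}\quad
\begin{enumerate}
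\item (BO) is globally well-posed in $H^{1/2}(\R)$, and the solution is unique in the class $L^\infty((0,T);H^{1/2})$ \cite[Theorem 1.1]{MP}. In particular, every such solution is a limit of smooth solutions in $C([0,T];H^{1/2})$.
\item Along these solutions, $\|\varphi\|_{L^2}$ and $\beta(\kappa)=\la(\kappa-L)^{-1}\psi,\psi\ra$ are constant, for all large $\kappa$ \cite{KLV}.
\end{enumerate}
\end{proposition}

The first half of the next proof is a case of an identity of Wu \cite{Wu}, which we derive without decay assumptions.

\begin{lemma}\label{L:eigen}
Let $\varphi\neq0$ be real, and suppose that $\psi=\Pi\varphi\in H^1_+$ satisfies $L\psi=c\psi$. Then $c>0$ and $\varphi=Q_{y_0,c}$ for some $y_0$.
\end{lemma}

\begin{proof}
For $\xi>0$ we have $(c+2\xi)\hat\psi(\xi)=\widehat{\varphi\psi}(\xi)$. The right side is continuous, and equals $\|\psi\|_{L^2}^2>0$ at $\xi=0$. As $\hat\psi\in L^2$, this forces $c\ne0$, and then $\hat\psi(0+)=\|\psi\|_{L^2}^2/c$.

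For $\eta>0$ we compute
$$L(e^{i\eta x}\psi)=(c-2\eta)e^{i\eta x}\psi+\Pi\big[e^{i\eta x}(I-\Pi)(\varphi\psi)\big].$$
Pair this with $\psi$ and use the symmetry of $L$:
$$2\eta\la e^{i\eta x}\psi,\psi\ra=\frac1{2\pi}\int_0^\eta\widehat{\varphi\psi}(\xi-\eta)\,\overline{\hat\psi(\xi)}\,d\xi .$$
Dividing by $\eta$ and letting $\eta\to0$ gives $\|\psi\|_{L^2}^2=4\pi c$. Thus $c>0$ and $\|\varphi\|_{L^2}^2=8\pi c$.

Next, $-2E_0(\varphi)=\la L\psi,\psi\ra=4\pi c^2$. On the other hand, with $K=\|D^{1/2}\varphi\|_{L^2}$, \eqref{E:GN} gives
$$E_0(\varphi)\ge\tfrac12K^2-2\sqrt\pi\,cK\ge-2\pi c^2 .$$
Equality holds throughout. Hence $\varphi$ is a nonnegative optimizer with $K^2=4\pi c^2$ and $\|\varphi\|_{L^2}^2=8\pi c$, so it is a translate of $Q_{0,c}$.
\end{proof}

\section{Commutator estimates}\label{S:comm}

A \emph{weight of scale} $R\ge1$ is a real function $g(x)=g_0((x-x_0)/R)$. Here $g_0$ ranges over a family that is bounded in every $C^k$, with $g_0'$ supported in a fixed compact set. For such a weight,
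\begin{equation}\label{E:ghat}
\int|\zeta|^\alpha|\hat g(\zeta)|\,d\zeta\lesssim_\alpha R^{-\alpha},\qquad\alpha>0 .
\end{equation}
In particular $\|Dg\|_{L^\infty}\lesssim R^{-1}$. We also use $|\int gp[u]|\lesssim\|g\|_{W^{1,\infty}}$ for $u$ in a bounded subset of $H^{1/2}$.

\begin{lemma}\label{L:comm}
Let $g$ be a weight of scale $R$, and let $u\in H^1$ be real. Then
\begin{gather}
\|[D,g]\|_{L^2\to L^2}+\|[D,g]\|_{H^{1/2}\to H^{1/2}}\lesssim R^{-1},\label{E:c1}\\
\|\partial_x[D,g]-g'D\|_{H^{1/2}\to H^{1/2}}\lesssim R^{-2},\label{E:c2}\\
\Big|\int g\,u_xDu\Big|\lesssim\|\zeta^2\hat g\|_{L^1}\|u\|_{L^2}^2\lesssim R^{-2}\|u\|_{L^2}^2,\label{E:c3}\\
\|[\Pi,g]\|_{L^2\to L^\infty}\lesssim R^{-1/2}.\label{E:c4}
\end{gather}
The first inequality in \eqref{E:c3} also holds for any real $g\in H^3$. If the weight $g$ has compact support, then
\begin{equation}\label{E:c5}
\Big|\int g\,(\Pi u)^k\Big|\lesssim R^{-1/2}\|u\|_{H^{1/2}}^k,\qquad k=3,4 .
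\end{equation}
\end{lemma}

\begin{proof}
Up to constants, the first three expressions have Fourier kernels $\hat g(\xi-\eta)$ times, respectively,
$$|\xi|-|\eta|,\qquad \xi(|\xi|-|\eta|)-(\xi-\eta)|\eta|,\qquad \eta|\xi|-\xi|\eta| ,$$
where the third has been symmetrized. The first factor is at most $|\xi-\eta|$ in size. If $\xi\eta>0$, the second equals $\pm(\xi-\eta)^2$ and the third vanishes. If $\xi\eta<0$, then $|\xi|,|\eta|\le|\xi-\eta|$, so both are $O(|\xi-\eta|^2)$. Young's inequality, $\la\xi\ra\lesssim\la\xi-\eta\ra\la\eta\ra$ and \eqref{E:ghat} now give \eqref{E:c1}--\eqref{E:c3}. For \eqref{E:c3}, compare \cite[Lemma 3]{KM} and \cite[Lemma 4.2]{Z}.

The kernel of $[\Pi,g]$ is $O((R+|x-y|)^{-1})$, which gives \eqref{E:c4}. Finally, with $\psi=\Pi u$, the transform of $\psi^k$ vanishes for $\zeta<0$, and for $\zeta>0$
$$|\widehat{\psi^k}(\zeta)|\lesssim\int_0^\zeta|\hat\psi(\eta)|\,|\widehat{\psi^{k-1}}(\zeta-\eta)|\,d\eta\lesssim\zeta^{1/2}\|\psi\|_{L^2}\|\psi\|_{L^{k-1}}^{k-1}.$$
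Together with \eqref{E:ghat}, this proves \eqref{E:c5}.
\end{proof}

\section{The local virial inequality}\label{S:virial}

In this section $u$ is a solution bounded in $H^{1/2}$, and constants may depend on $V$ and on this bound. Put $s_\sigma=s-2V_\sigma p+V_\sigma^2m$.

\begin{lemma}[fluxes]\label{L:flux}
Fix $z_0>0$. If $g$ is a weight of scale $R$ supported in $\{\sigma x\ge z_0R\}$, then
$$\frac d{dt}\int gm=\int g'p_\sigma+O(R^{-2}),\qquad\frac d{dt}\int gp_\sigma=\int g's_\sigma+O(R^{-2}).$$
If $V$ is constant, no condition on the support is needed.
\end{lemma}

\begin{proof}
We compute as if $u$ were smooth. This is justified by mollifying in $x$: the mollified function solves (pBO) up to an error that tends to zero in $L^2$, boundedly on compact time intervals, and the gradients of $\int gm$ and $\int gp$ are bounded in $L^2$ on bounded subsets of $H^1$.

Write $u_t=P_x+V_\sigma u_x+(\tilde Vu)_x$, where $\tilde V=V-V_\sigma$. Then
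$$\frac d{dt}\int gm=\int g'(p-V_\sigma m)-\int g\,u_xDu+\int(g\tilde V'-g'\tilde V)m .$$
The last two terms are $O(R^{-2})$, by \eqref{E:c3} and the decay of $\tilde V$ on the support of $g$.

The gradient of $\int gp$ is $-Z$, where $Z=2gP+[D,g]u$. Since $P$ is bounded in $H^{-1/2}$, \eqref{E:c2} gives
$$-\int ZP_x=\int g'P^2+\int P\,\partial_x[D,g]u=\int g's+O(R^{-2}).$$
The term $V_\sigma u_x$ contributes $-V_\sigma\int g'p$.

It remains to bound $\int Z(\tilde Vu)_x$. Split $\tilde V=V_1+V_2$, where $V_1$ is bounded and supported in $\{\sigma x\le z_0R/2\}$, and $\|V_2\|_{H^4}\lesssim R^{-2}$. Near the support of $V_1$ we have $Z=D(gu)$. Off the diagonal, $\partial_xD$ has kernel $O(|x-y|^{-3})$. So Young's inequality gives $|\int Z_xV_1u|\lesssim R^{-2}$. The contribution of $V_2$ is
$$2\int gV_2\,u_xDu+2\int gV_2'\,uDu-\int gu^2(V_2u)_x+\int([D,g]u)(V_2u)_x .$$
Each term is $O(\|V_2\|_{H^4})$. We use \eqref{E:c3} for the first, the $H^{1/2}$ bound for the second, integration by parts for the third, and \eqref{E:c1} for the fourth. Thus
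$$\frac d{dt}\int gp=\int g'(s-V_\sigma p)+O(R^{-2}).$$
Subtracting $V_\sigma$ times the first identity completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:virial}]
We have
$$G_x=\sigma\Gamma'(z),\qquad G_t=\dot R\,(\Gamma-z\Gamma')-\dot a\,\Gamma' .$$
Both are weights of scale $R$. Since $a\ge0$, both are supported in $\{\sigma x\ge z_0R\}$. By Lemma \ref{L:flux},
$$\frac{dF}{dt}=\int\big(G_{tt}m+2G_{tx}p_\sigma+G_{xx}s_\sigma\big)+O(R^{-2}).$$
With $w=\sigma(\dot a+z\dot R)$, we find
$$G_{xx}=R^{-1}\Gamma'',\qquad G_{tx}=-wG_{xx},\qquad G_{tt}=w^2G_{xx}+\ddot R\,(\Gamma-z\Gamma').$$
The function $\Gamma-z\Gamma'$ is bounded, and $s_\sigma-2wp_\sigma+w^2m=s-2bp+b^2m$. Therefore
$$\frac{dF}{dt}=\frac1R\int\Gamma''(z)(s-2bp+b^2m)+O(R^{-2}+|\ddot R|).$$
Now apply Lemma \ref{L:square}. The term $\partial_x(\Im\psi)^3$ contributes $O(R^{-2})$ after an integration by parts. Both $\Gamma''(z)$ and $b\Gamma''(z)$ are compactly supported weights of scale $R$. So by \eqref{E:c5} the terms with $\psi^4$ and $\psi^3$ contribute $O(R^{-3/2})$.
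\end{proof}

\section{Application of the local virial inequality to (pBO)}\label{S:appl}

We continue to assume that $u$ is bounded in $H^{1/2}$. For $\Gamma\in\cG$ and $t\ge1$, let $F_{\sigma,\Gamma}$ be the functional of Theorem \ref{T:virial} with $a=0$ and $R=t$:
$$F_{\sigma,\Gamma}(t)=\int\big[(\Gamma-z\Gamma')(z)\,m+\sigma\Gamma'(z)\,p_\sigma\big]dx,\qquad z=\sigma x/t .$$

\begin{proposition}[asymptotic velocity]\label{P:vel}
For each $\Gamma\in\cG$, the limit $\ell_\sigma(\Gamma)=\lim_{t\to\infty}F_{\sigma,\Gamma}(t)$ exists. If $\Gamma$ is bounded, then
\begin{equation}\label{E:vel1}
\int\Gamma(\sigma x/t)\,m\,dx\to\ell_\sigma(\Gamma).
\end{equation}
Hence $|\ell_\sigma(\Gamma)|\lesssim\|\Gamma\|_{L^\infty}$, and on $C_c^\infty(0,\infty)$ the functional $\ell_\sigma$ is a finite positive measure $\nu_\sigma$. For every real $\chi\in C_c^\infty(\R\setminus\{0\})$,
\begin{equation}\label{E:vel2}
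\int\chi(x/t)\big(p-(V_{\sgn x}+x/t)m\big)dx\to0 .
\end{equation}
\end{proposition}

\begin{proof}
The function $F_{\sigma,\Gamma}$ is bounded. If $\Gamma''\ge0$, its derivative is at least $-Ct^{-3/2}$, so it converges. Every element of $\cG$ is a difference of two convex elements, so the limit always exists.

If $\Gamma$ is bounded, Lemma \ref{L:flux} gives
$$\frac d{dt}\Big(t\int\Gamma(\sigma x/t)\,m\Big)=F_{\sigma,\Gamma}(t)+O(t^{-1}),$$
and \eqref{E:vel1} follows by integration. Subtracting \eqref{E:vel1} from the limit of $F_{\sigma,\Gamma}$ yields \eqref{E:vel2}, when we take $\Gamma'(z)=\chi(\sigma z)$ for $z>0$ and treat each sign separately.
\end{proof}

Fix $\Gamma_*\in\cG$ with $\Gamma_*(z)=0$ for $z\le1$ and $\Gamma_*(z)=z-2$ for $z\ge3$. We require $\Gamma_*''\ge0$, with strict inequality on $[\frac32,\frac52]$. For $v\ge0$ and $\epsilon>0$, set
$$\Gamma_{v,\epsilon}(X)=\tfrac\epsilon2\,\Gamma_*\big(2(X-v)/\epsilon\big).$$
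This function belongs to $\cG$ and differs from $\max(X-v,0)$ by $O(\epsilon)$.

\begin{proposition}[vanishing of the variance]\label{P:var}
Let $R_0\ge16$ and $\epsilon=R_0^{-1/4}$. Suppose that $t_n\to\infty$, $\sigma x_n\ge3R_0$, and $v_n=\sigma x_n/t_n\to v<\infty$. Put
$$c=V_\sigma+\sigma v,\qquad\varphi_n(\tau,y)=u(t_n+\tau,x_n+\sigma v_n\tau+y).$$
Then
\begin{equation}\label{E:var1}
\limsup_{n\to\infty}\frac1{R_0}\int_0^{R_0}\int_{|y|\le R_0/4}\big(\cA[\varphi_n]-c\varphi_n\big)^2dy\,d\tau\lesssim\epsilon .
\end{equation}
If $v=0$, then also
\begin{equation}\label{E:var2}
\limsup_{n\to\infty}\Big|\sigma\int\Gamma_*'\Big(2+\frac{\sigma(x-x_n)}{R_0}\Big)p_\sigma[u(t_n)]\,dx-\ell_\sigma(\Gamma_{0,\epsilon})\Big|\lesssim\epsilon .
\end{equation}
The constants may depend on $v$, but not on $R_0$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{T:virial} on $I_n=[\frac23t_n,2t_n]$, with $\Gamma=\Gamma_*$ and
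$$a(t)=v_nt-2R_0,\qquad R(t)=\big(R_0^2+\epsilon^2(t-t_n)^2\big)^{1/2}.$$
Call the resulting functional $F_n$. We have $a\ge0$ on $I_n$ and $|\dot R|\le\epsilon$. The total error in \eqref{E:virial} is controlled by
\begin{equation}\label{E:err}
\int_\R\big(R^{-3/2}+|\ddot R|\big)dt\lesssim\epsilon^{-1}R_0^{-1/2}+\epsilon=2\epsilon .
\end{equation}

At \emph{both} endpoints $t$ of $I_n$, we have $a(t)/t\to v$ and $R(t)/t\to\epsilon/2$ as $n\to\infty$. Hence, at these two times, with $X=\sigma x/t$,
\begin{gather*}
\|G_x-\sigma\Gamma_{v,\epsilon}'(X)\|_{W^{1,\infty}_x}=o(1),\\
\|G_t-(\Gamma_{v,\epsilon}-X\Gamma_{v,\epsilon}')(X)\|_{L^\infty_x}=O(\epsilon)+o(1).
\end{gather*}
For the second relation, note that $G_t=-v_n\Gamma_*'(z)+O(\epsilon)$ and $\Gamma_{v,\epsilon}-X\Gamma_{v,\epsilon}'=-v\Gamma_{v,\epsilon}'+O(\epsilon)$. By Proposition \ref{P:vel}, at both endpoints
\begin{equation}\label{E:ends}
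F_n=\ell_\sigma(\Gamma_{v,\epsilon})+O(\epsilon)+o(1).
\end{equation}
Integrating \eqref{E:virial} over $I_n$, we conclude that
$$\limsup_{n\to\infty}\int_{I_n}\frac1R\int\Gamma_*''(z)\big(\cA[u]-bu\big)^2dx\,dt\lesssim\epsilon .$$
On the region in \eqref{E:var1} we have $R_0\le R\le\frac98R_0$. There $z=(2R_0+\sigma y)/R$ lies in $[\frac32,\frac52]$, and $|b-c|\le3\epsilon+o(1)$. This gives \eqref{E:var1}.

By \eqref{E:virial} and \eqref{E:err}, $F_n$ is nondecreasing up to an error $O(\epsilon)$. So \eqref{E:ends} holds at $t=t_n$ as well. At that time $G_t=-v_n\Gamma_*'(z)$, which tends to zero if $v=0$. This gives \eqref{E:var2}.
\end{proof}

\section{Liouville theorem for (BO)}\label{S:Liouville}

\begin{proof}[Proof of Theorem \ref{T:Liouville}]
In a moving frame $\varphi$ solves (BO), so Proposition \ref{P:BO} applies. Let $L$ be the Lax operator of $\varphi(\tau)$, let $\psi=\Pi\varphi(\tau)$, and fix a large $\kappa$. The quantity
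$$N=\|(\kappa-L)^{-1}(L-c)\psi\|_{L^2}^2=\|\psi\|_{L^2}^2-2(\kappa-c)\beta(\kappa)-(\kappa-c)^2\beta'(\kappa)$$
is independent of $\tau$. By \eqref{E:LA}, for every $\tau$,
\begin{equation}\label{E:N}
N\lesssim\|\cA[\varphi(\tau)]-c\varphi(\tau)\|_{H^{-1}}^2 .
\end{equation}
We show that the right side tends to zero along suitable times.

Choose $\omega(R)\in(0,1]$ tending to zero and bounding the average in \eqref{E:hyp} for large $R$. There is a time $\tau_R\in[0,\omega^{1/2}R]$ at which
\begin{equation}\label{E:inner}
\int_{|y|\le R/4}(\cA[\varphi]-c\varphi)^2dy\le\omega^{1/2}.
\end{equation}
Let $\chi_R=\chi(y/R)$, where $\chi\in C_c^\infty(-\frac14,\frac14)$ takes values in $[0,1]$ and equals $1$ near $0$. Put $f_R=(1-\chi_R)\varphi(\tau_R)$. Apply the first identity of Lemma \ref{L:flux}, with constant potential, to smooth approximations of $\varphi$. This gives
$$\|f_R\|_{L^2}^2\le\|(1-\chi_R)\varphi(0)\|_{L^2}^2+C\tau_R/R\to0 .$$
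As $f_R$ is bounded in $H^{1/2}$, it also tends to zero in $L^4$. At time $\tau_R$,
\begin{align*}
(1-\chi_R)(\cA[\varphi]-c\varphi)={}&(\varphi-c)f_R-\bar\psi\big(\Pi f_R+[\Pi,\chi_R]\varphi\big)\\
&-2Df_R-2[D,\chi_R]\varphi .
\end{align*}
This tends to zero in $H^{-1}$ by \eqref{E:c1} and \eqref{E:c4}. Combining with \eqref{E:inner} and \eqref{E:N}, we obtain $N=0$.

Thus, at $\tau=0$, $\psi=(\kappa-c)(\kappa-L)^{-1}\psi$. So $\psi\in H^1_+$ and $L\psi=c\psi$. By Lemma \ref{L:eigen}, either $\varphi(0)=0$, or $c>0$ and $\varphi(0)=Q_{y_0,c}$. These are stationary solutions of \eqref{E:BOc}, and uniqueness finishes the proof.
\end{proof}

\section{Soliton resolution for (pBO)}\label{S:res}

If $V'\le0$, then $\|u(t)\|_{L^2}$ is bounded by \eqref{E:mass}. If $V'\ge0$, it is nondecreasing, so it is bounded unless it tends to infinity. We may therefore assume throughout that $u$ is bounded in $L^2$, hence in $H^{1/2}$. We also assume that $V$ is either Schwartz, or monotone and not constant.

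\begin{lemma}[profiles away from the potential]\label{L:prof}
Suppose that $t_n\to\infty$, $\sigma x_n\to+\infty$, and $u(t_n,x_n+\cdot)\wk\varphi_0\ne0$. Then $\varphi_0=Q_{y_0,c}$ for some $y_0$, where
$$c=V_\sigma+\lim_{n\to\infty}x_n/t_n>0 .$$
For each $\delta>0$, only finitely many values $c>\delta$ arise in this way.
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:flux} with a weight of scale $|x_n|$. It shows that the mass of $u(t_n)$ in $\{\sigma x\ge\frac12|x_n|\}$ is at most $o(1)+Ct_n/|x_n|$. Since $\varphi_0\ne0$, the sequence $v_n=\sigma x_n/t_n$ is bounded. Pass to a subsequence along which $v_n\to v$ and Lemma \ref{L:limit} holds with $w_n=\sigma v_n$.

The limit $\varphi$ solves \eqref{E:BOc} with $c=V_\sigma+\sigma v$, and $\varphi(0)=\varphi_0$. Proposition \ref{P:var} applies for every $R_0\ge16$. By weak lower semicontinuity and Fatou's lemma, $\varphi$ satisfies \eqref{E:hyp}. Theorem \ref{T:Liouville} now gives $\varphi_0=Q_{y_0,c}$ with $c>0$. Since $\varphi_0$ determines $c$, the whole sequence $v_n$ converges.

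If $v>0$, then \eqref{E:vel1} and \eqref{E:Qint} imply $\nu_\sigma(\{v\})\ge4\pi c$. The last assertion follows because $\nu_\pm$ are finite measures.
\end{proof}

Let $\cK$ be the set of weak limits of $u(t_n)$ along sequences $t_n\to\infty$. It is bounded and weakly compact in $H^{1/2}$. By Lemma \ref{L:limit} with $x_n=w_n=0$, through each of its points passes a weak solution of (pBO) that stays in $\cK$ for all $t\in\R$.

\begin{lemma}[the trapped part]\label{L:K}
If $V$ is monotone and not constant, then $\cK=\{0\}$. If $V$ is Schwartz, then $\cK$ is compact in $L^q$ for $2<q<\infty$, and \eqref{E:nonrad} holds. In both cases
\begin{equation}\label{E:tail}
\lim_{|x|\to\infty}\ \sup_{\varphi\in\cK}\|\varphi\|_{L^2(x-1,x+1)}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $V$ be monotone, and let $I$ be an interval on which $V'\ne0$. By \eqref{E:mass}, $\int_0^\infty\int|V'|u^2<\infty$. So any limit solution $\varphi$ as above vanishes on $\R\times I$. We now use the unique continuation argument of Kenig, Ponce \& Vega \cite{KPV}. For real $\omega\in C_c^\infty(\R)$, let $f=\int\omega(\tau)\varphi(\tau)\,d\tau$. On $I$ we have $f=0$ and, by the equation, $\partial_xDf=0$. Since $2\partial_x^2\Pi f=f''+i\partial_xDf$, the function $\Pi f$ agrees on $I$ with an affine function $l$. Then $(\Pi f-l)(x+i)^{-2}\in L^2_+$ vanishes on an interval, hence everywhere. So $\Pi f=l$, which forces $f=0$. Thus $\varphi\equiv0$.

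Let $V$ be Schwartz. If \eqref{E:tail} failed, we could find $|x_n|\to\infty$ and $t_n\ge n|x_n|$ with $\|u(t_n)\|_{L^2(x_n-1,x_n+1)}\gtrsim1$. A subsequence would give a nonzero profile with $c=0$, contradicting Lemma \ref{L:prof}. So \eqref{E:tail} holds. By \eqref{E:L3}, the elements of $\cK$ have uniformly small tails in $L^3$. Hence $\cK$ is compact in $L^3$, and by interpolation in each $L^q$, $2<q<\infty$.

To prove \eqref{E:nonrad}, let $16\le R$ and $2R\le R'$. Apply \eqref{E:var2} with $R_0=R$, $x_n=3\sigma R$, and again with $R_0=R'$, $x_n=3\sigma R'$. By Proposition \ref{P:vel}, the two values of $\ell_\sigma$ differ by $O(R^{-1/4})$. Therefore
$$\limsup_{t\to\infty}\Big|\int\chi\,p[u(t)]\Big|\lesssim R^{-1/4},\qquad\chi=\Gamma_*'\Big(\frac{\sigma x}R-1\Big)-\Gamma_*'\Big(\frac{\sigma x}{R'}-1\Big).$$
Here $0\le\chi\le1$ is compactly supported in $\{\sigma x\ge2R\}$, and $\chi=1$ on $\{4R\le\sigma x\le2R'\}$. By \eqref{E:kin} and Fatou's lemma, every $\varphi\in\cK$ satisfies
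$$\int\chi\,e[\varphi]\le\tfrac13\|\varphi\|_{L^3(|x|\ge2R)}^3+CR^{-1/4}.$$
Let $R'\to\infty$, and then $R\to\infty$.
\end{proof}

Call $\delta>0$ \emph{regular} if it is not one of the countably many speeds in Lemma \ref{L:prof}.

\begin{proposition}[soliton trajectories]\label{P:track}
Let $\delta$ be regular. There are finitely many speeds $c_j>\delta$, signs $\sigma_j$ and $C^1$ paths $a_j$ satisfying (1) of Theorem \ref{T:step}, such that
\begin{equation}\label{E:track}
u(t,a_j(t)+\cdot)\wk Q_{0,c_j}\qquad\text{as }t\to\infty .
\end{equation}
If a sequence $(t_n,x_n)$ as in Lemma \ref{L:prof} has a profile with $c>\delta$, then $\min_j|x_n-a_j(t_n)|$ is bounded.
\end{proposition}

\begin{proof}
Let $U(t)=\varrho*u(t)$, where $\varrho(x)=\pi^{-1}(1+x^2)^{-1}$. For every $k$, the functions $\partial_x^kU$ and $\partial_t\partial_x^kU$ are bounded and continuous. Weak convergence of translates of $u$ implies locally uniform convergence of the corresponding translates of $\partial_x^kU$. We have
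$$\varrho*Q_{0,c}=Q_{0,c/(1+c)} .$$
This function has a single critical point, a nondegenerate maximum at $0$ of height $4c/(1+c)$.

Put $\theta=4\delta/(1+\delta)$. By \eqref{E:tail}, there is $\rho$ such that $|\varrho*\varphi(x)|\le\theta/2$ for all $|x|\ge\rho$ and $\varphi\in\cK$. Consider the closed set
$$Z=\{(t,x):\ t\ge T,\ |x|\ge\rho,\ U(t,x)\ge\theta,\ U_x(t,x)=0\}.$$
If $(t_n,x_n)\in Z$ and $t_n\to\infty$, then $|x_n|\to\infty$ by the choice of $\rho$. By Lemma \ref{L:prof}, a subsequence of $u(t_n,x_n+\cdot)$ converges weakly to some $Q_{0,c}$ with $c\ge\delta$. As $\delta$ is regular, $c$ belongs to the finite set of speeds greater than $\delta$.

It follows that, if $T$ is large, then on $Z$ we have $|x|>\rho$, $U>\theta$, and $U_{xx}\le-\gamma$ for some $\gamma>0$. By the implicit function theorem, $Z$ is locally a $C^1$ graph over $t$, with bounded slope $-U_{xt}/U_{xx}$. Since $Z$ is closed, each local graph extends to all of $[T,\infty)$. The slice $t=T$ is compact and discrete. So $Z$ is a finite union of disjoint graphs $x=a_j(t)$, and $\sigma_ja_j\to+\infty$ for suitable signs $\sigma_j$. We extend the $a_j$ to $[0,T]$ arbitrarily.

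The continuous function $U(t,a_j(t))$ has only finitely many limit points, so it converges. This defines $c_j$ and proves \eqref{E:track}. We pass to the limit in
$$U_{xt}=\varrho''*(Du+Vu-\tfrac12u^2)$$
at $x=a_j(t)$, using the equation for $Q_{0,c_j}$. This gives $\dot a_j=-U_{xt}/U_{xx}\to c_j-V_{\sigma_j}$. If $a_j-a_k$ were bounded along a sequence of times tending to infinity, then $\varrho*Q_{0,c_j}$ would have a second critical point or a degenerate one. Hence $|a_j-a_k|\to\infty$.

Finally, suppose that $u(t_n,x_n+\cdot)\wk Q_{y_0,c}$ with $c>\delta$. For large $n$, $U(t_n)$ has a local maximum near $x_n+y_0$ of height greater than $\theta$, and this point lies in $Z$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:step} and \ref{T:loc}]
When $\delta$ decreases, the paths already constructed are unchanged for large $t$. We thus obtain a single sequence $(c_j,\sigma_j,a_j)$, which we order by decreasing speed. If $V$ is Schwartz, all $\sigma_j=+$, because $c_j=\lim a_j(t)/t>0$. For regular $\delta$, put
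$$S_\delta=\sum_{c_j>\delta}Q_{a_j,c_j},\qquad r=u-S_\delta .$$
By \eqref{E:track} and the separation of the paths, $r(t,a_j(t)+\cdot)\wk0$ when $c_j>\delta$. Hence
$$\|u\|_{H^{1/2}}^2=\|r\|_{H^{1/2}}^2+\sum_{c_j>\delta}\|Q_{0,c_j}\|_{H^{1/2}}^2+o(1).$$
So $\sum c_j<\infty$, and $\limsup_t\|r\|_{H^{1/2}}$ is bounded independently of $\delta$.

\emph{Step 1: the remainder in $L^3$.} Fix a metric for the weak topology on a large ball of $H^{1/2}$. Let $u_{\rm core}(t)$ be a point of $\cK$ nearest to $u(t)$, so that $u(t)-u_{\rm core}(t)\wk0$. In the monotone case $u_{\rm core}=0$.

Consider any weak limit of $(r-u_{\rm core})(t_n,x_n+\cdot)$ with $t_n\to\infty$. If $x_n$ is bounded, this limit is zero. If $|x_n|\to\infty$, then $u_{\rm core}$ does not contribute, by \eqref{E:tail}. In that case the limit is zero if $x_n$ stays within a bounded distance of a path with $c_j>\delta$. Otherwise it is zero or a soliton with $c<\delta$, by Lemma \ref{L:prof} and Proposition \ref{P:track}. In all cases it is bounded pointwise by $4\delta$. So \eqref{E:L3} gives
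\begin{equation}\label{E:step1}
\limsup_{t\to\infty}\|r-u_{\rm core}\|_{L^3}^3\lesssim\delta .
\end{equation}

\emph{Step 2: strong convergence between two rays.} Let $\chi\in C_c^\infty(\R\setminus\{0\})$ be nonnegative, with $X+V_{\sgn X}\ge\frac32\delta$ on its support. If $x_n/t_n\in\operatorname{supp}\chi$, any nonzero profile of $u$ at $(t_n,x_n)$ has $c>\delta$, and is therefore accounted for in $S_\delta$. By \eqref{E:L3}, $\int\chi(x/t)|r|^3\to0$.

Insert $u=S_\delta+r$ in \eqref{E:vel2}. The cross terms tend to zero, because $r(t,a_j+\cdot)\wk0$ and the paths separate. The contribution of each soliton tends to zero by \eqref{E:Qint}, since $V_{\sigma_j}+a_j/t\to c_j$. Using \eqref{E:kin}, we are left with
$$\int\chi(x/t)\Big(e[r]+\tfrac12(V_{\sgn x}+x/t)\,r^2\Big)dx\to0 .$$
Both terms are nonnegative, and the coefficient of $r^2$ is at least $\frac34\delta$.

\emph{Step 3: the far right.} Let $B=1+|V_+|+\sup_t\|u\|_{L^2}^2/8\pi$. Every profile has $c\le\sup_t\|u\|_{L^2}^2/8\pi$. So there are none in $x\ge Bt$, and $\|u(t)\|_{L^3(x\ge Bt)}\to0$.

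Apply Theorem \ref{T:virial} with $\Gamma=\Gamma_*$, $\sigma=+$, $a=0$ and $R=R_1+Bt$. It gives $F(t)\ge F(0)-CR_1^{-1/2}$, and $F(0)\to0$ as $R_1\to\infty$. By convexity, $\Gamma_*-z\Gamma_*'\le-\Gamma_*'$. So \eqref{E:kin} yields
$$F(t)\le-\int\Gamma_*'(z)\big(e[u]+(B+V_+)m\big)dx+o(1)\qquad\text{as }t\to\infty .$$
For large $t$ we have $\Gamma_*'(z)=1$ on $x\ge4Bt$. Letting $t\to\infty$ and then $R_1\to\infty$, we find $\int_{x\ge4Bt}(u^2+e[u])\to0$. The same holds for $S_\delta$, and hence for $r$. Together with Step 2, this shows that
\begin{equation}\label{E:step3}
\int_{\Omega_{2\delta}(t)}(r^2+e[r])\,dx\to0 .
\end{equation}

\emph{Step 4: conclusion.} Take regular numbers $\delta_k\downarrow0$. By \eqref{E:step1} and \eqref{E:step3}, there are times $T_k\uparrow\infty$ such that, for $t\ge T_k$ and $\delta=\delta_k$,
$$\|r\|_{H^{1/2}}\lesssim1,\qquad\|r-u_{\rm core}\|_{L^3}^3+\int_{\Omega_{2\delta_k}(t)}(r^2+e[r])\lesssim\delta_k .$$
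Set $\delta(t)=\delta_k$ on $[T_k,T_{k+1})$. Then $u-S-u_{\rm core}$ is bounded in $H^{1/2}$ and tends to zero in $L^3$, hence in $L^q$ for $2<q<\infty$. Assertion (2) holds because $\Omega_\eta(t)\subset\Omega_{2\delta_k}(t)$ once $2\delta_k\le\eta$. The remaining assertions are in Lemma \ref{L:K} and Proposition \ref{P:track}.
\end{proof}

\begin{remark}[the trapped part can be nonzero]\label{R:core}
Let $V$ be Schwartz, and suppose that $\la(D+V)f,f\ra<0$ for some real $f\in C_c^\infty$. This holds for $V=W(hx)$ if $W$ takes a negative value and $h$ is small. Consider
$$\tfrac12\|D^{1/2}w\|_{L^2}^2+\tfrac12\int Vw^2+\tfrac16\int|w|^3$$
on $\{w\in L^3:D^{1/2}w\in L^2\}$. This functional is coercive and weakly lower semicontinuous, and its infimum is negative. It therefore has a minimizer $w\ge0$, $w\neq0$, which solves $Dw+Vw+\frac12w^2=0$. Test this equation against a cutoff $\chi(x/R)$. Since $\|D[\chi(x/R)]\|_{L^{3/2}}\to0$, we get $w\in L^2$. The equation then gives $w\in H^1$. So $u=-w$ is a stationary solution of (pBO), for which $\cK=\{-w\}$.
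\end{remark}

\end{document}
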